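\documentclass[11pt]{article}
\usepackage{microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Sub}{\mathsf{Sub}}
\newcommand{\HOM}{\mathsf{HOM}}
\newcommand{\ColIso}{\mathsf{ColIso}}
\newcommand{\tw}{\mathit{tw}}
\newcommand{\pw}{\mathit{pw}}
\newcommand{\td}{\mathit{td}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\nxt}{\operatorname{next}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}

\title{Graph Homomorphism Functions: Monotone Boolean Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Boolean function that decides whether a graph with $n$ vertices of each color contains a properly colored copy of a fixed pattern $H$. Komarath, Pandey and Rahul showed that the polynomial enumerating these copies has monotone \emph{arithmetic} circuit, branching program and formula complexity $\Theta(n^{\tw(H)+1})$, $\Theta(n^{\pw(H)+1})$ and $\Theta(n^{\td(H)})$, where $\tw$, $\pw$ and $\td$ are treewidth, pathwidth and treedepth. We prove that, for every pattern, the same three exponents hold for monotone \emph{Boolean} computation. Our formula bound is tight up to a constant factor. Our circuit and branching program bounds are tight up to a polylogarithmic factor, which disappears when the formal degree is bounded. The arithmetic theorems are thus a special case.

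The best earlier exponents for general patterns in the Boolean setting were $\Omega(\tw/\log\tw)$ for circuits and $\widetilde\Omega(\td^{1/3})$ for formulas. Our results prove the monotone cases of the conjectures that these exponents are linear. They also determine the monotone exponents of the uncolored homomorphism problem, and give arithmetic lower bounds for every polynomial with non-negative coefficients that detects the pattern.
\end{abstract}

\section{Introduction}

Three lines of research meet in this paper: pattern detection, graph parameters, and monotone computation. We go through them in turn and then state the question that they leave open.

The first is \emph{pattern detection}. Fix a pattern graph $H$. The homomorphism problem $\HOM_H$ asks whether a given host graph admits a homomorphism from $H$. In the colored subgraph isomorphism problem $\Sub_H$, the host has $n$ vertices of color $v$ for each vertex $v$ of $H$, and we ask for a copy of $H$ in which every vertex has its own color. Clique detection and bounded-distance connectivity are essentially the cases where $H$ is complete or a path. Each of the two problems has an algebraic counterpart with one monomial per solution, namely the homomorphism polynomial and the colored isomorphism polynomial $\ColIso_H$.

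The second is the study of \emph{graph parameters}. Dynamic programming solves $\Sub_H$ with circuits of size $O(n^{\tw(H)+1})$, branching programs of size $O(n^{\pw(H)+1})$, and formulas of size $O(n^{\td(H)})$ \cite{DST02,BKS18,KPR23}. It is conjectured that circuits need size $n^{\Omega(\tw(H))}$ and formulas need size $n^{\Omega(\td(H))}$ for every pattern (see \cite{KR20}). In unrestricted models these conjectures would separate major complexity classes. Marx \cite{Mar10} obtained the exponent $\Omega(\tw/\log\tw)$ for algorithms under the Exponential Time Hypothesis.

The third is \emph{monotone computation}, to which all three upper bounds belong. Komarath, Pandey and Rahul \cite{KPR23} proved that they are optimal for monotone arithmetic computation of the two polynomials. Later work treated bounded depth \cite{BCCD25,KN26}, sum-product queries over semirings \cite{FKZ24}, and symmetric circuits \cite{DPS26}. The monotone arithmetic arguments rely on the fact that a wrong monomial, once produced, stays in the output. A Boolean circuit is not constrained in this way. It may use the identities $x\wedge x=x$ and $x\vee(x\wedge y)=x$, so it can produce any number of wrong monomials as long as they are absorbed.

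Accordingly, less is known about monotone Boolean computation. For the $k$-clique, Alon and Boppana \cite{AB87} proved the lower bound $\Omega((n/\log n)^k)$. For general patterns, the best lower bounds that we know of are $n^{\Omega(\tw/\log\tw)}$ for circuits, by the method of Li, Razborov and Rossman \cite{LRR17,Ros18}, and $n^{\widetilde\Omega(\td^{1/3})}$ for formulas, by Kush and Rossman \cite{KR20}. For branching programs we know of no earlier bound in terms of pathwidth. This raises the question of whether the Boolean identities lower any of the three exponents for some pattern. We show that they never do.

\subsection{Our contributions}

Throughout, $H$ is a fixed graph with at least one edge and no isolated vertices, and asymptotic notation hides constants that depend only on $H$. We write $D$ for an upper bound on the formal degree of a computation (Definition~\ref{def:circuit}). It may depend arbitrarily on $n$. We put
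\[
  \lambda=\min\{D,\log_2 n\}.
\]
So $\lambda\le\log_2 n$ for every computation, and $\lambda=O(1)$ when the formal degree is bounded.

For circuits, the exponent is given by treewidth.

\begin{theorem}\label{thm:ckt}
Every monotone Boolean circuit of formal degree at most $D$ for $\Sub_{H,n}$ has size $\Omega\bigl(n^{\tw(H)+1}/\lambda^{\tw(H)+1}\bigr)$. In particular, the monotone circuit complexity of $\Sub_{H,n}$ is $n^{\tw(H)+1}$ up to a polylogarithmic factor.
\end{theorem}

For nondeterministic branching programs, the Boolean analogue of algebraic branching programs (ABPs), it is given by pathwidth.

\begin{theorem}\label{thm:bp}
Every monotone Boolean branching program of formal degree at most $D$ for $\Sub_{H,n}$ has size $\Omega\bigl(n^{\pw(H)+1}/\lambda^{\pw(H)-1}\bigr)$. In particular, the monotone branching program complexity of $\Sub_{H,n}$ is $n^{\pw(H)+1}$ up to a polylogarithmic factor.
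\end{theorem}

For formulas, it is given by treedepth, and no logarithm is lost.

\begin{theorem}\label{thm:formula}
The monotone Boolean formula complexity of $\Sub_{H,n}$ is $\Theta\bigl(n^{\td(H)}\bigr)$.
\end{theorem}

\begin{remark}
We do not know whether the powers of $\lambda$ in Theorems~\ref{thm:ckt} and~\ref{thm:bp} are necessary. For cliques, Theorem~\ref{thm:ckt} loses the same factor as \cite{AB87}. Our bounds are worst-case bounds for monotone models. Unlike those of \cite{LRR17,KR20}, they say nothing about bounded-depth computation with negations.
\end{remark}

The three theorems have the following consequences.

\begin{itemize}
\item The conjectured bounds $n^{\Omega(\tw(H))}$ and $n^{\Omega(\td(H))}$ hold for monotone circuits and formulas.\footnote{Kush and Rossman count gates of unbounded fan-in, whereas we count wires. After repeated inputs are removed, a formula with $g$ such gates has $O(gn^2)$ wires and a circuit has $O(g^2+gn^2)$ wires. So our exponents remain linear under their convention.} This closes, for monotone computation, the gap in the Boolean setting pointed out in \cite{KPR23}.
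\item The same bounds hold for the uncolored problem $\HOM_H$, with $H$ replaced by its core (Theorem~\ref{thm:hom}).
\item The same bounds hold for the monotone arithmetic complexity of every polynomial with non-negative coefficients that is positive on exactly the yes-instances of $\Sub_H$ (Theorem~\ref{thm:poly}). For the polynomial $\ColIso_H$ we have $\lambda=O(1)$, and we recover the three main theorems of \cite{KPR23} with no loss.
\end{itemize}

\subsection{Proof ideas}

All three proofs use the single copies of $H$ as yes-instances. The no-instances come from an unsatisfiable system of constraints on the edges of $H$. Each host vertex receives a random label, and two host vertices are joined when their labels satisfy the relevant constraint.

For Theorems~\ref{thm:ckt} and~\ref{thm:bp} we use parity constraints and approximate each gate by a small set of terms. A term specifies a few host vertices, together with the set of edges of $H$ on which a constraint may still fail. Thus it records a position in a graph searching game. An AND gate merges two positions, and plucking a sunflower removes searchers. A circuit that is too small then yields a winning strategy with too few searchers. For a branching program, the strategy is one against an invisible fugitive, which is why pathwidth appears.

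For Theorem~\ref{thm:formula} we use a chain of implications laid out along a long walk in $H$. The walk traverses every connected subgraph, recursively. We consider reversible pebbling of this chain, where the cost is the number of \emph{distinct vertices of $H$} that carry pebbles. The main step (Lemma~\ref{lem:safe}) shows that the cost is at least $\td(H)$. This produces a linear functional which forces the leaves of a formula to have large Fourier coefficients involving $\td(H)$ host vertices. Parseval's identity then bounds the number of leaves from below.

\paragraph{Comparison with previous techniques:}
The proofs in \cite{KPR23} read a decomposition of $H$ from the parse tree of one monomial. This step has no direct Boolean analogue. The method of \cite{LRR17} works with random host graphs that have independent edges, and its exponent is $o(\tw)$ for hypercubes \cite{Ros19}.

We use the approximation method of Razborov \cite{Raz85} and Alon and Boppana \cite{AB87}, with the sunflower argument of Erd\H{o}s and Rado \cite{ER60}. The parity constraints are those of Tseitin \cite{Tse68} and of Cai, F\"urer and Immerman \cite{CFI92}. Atserias, Bulatov and Dalmau \cite{ABD07} used them to show that treewidth governs local consistency algorithms. Building a monotone function from an unsatisfiable system in this way goes back to Raz and McKenzie \cite{RM99}, and is the basis of the lifting theorems in \cite{GP14,GGKS18,dRV25}. The exponent in Theorem~\ref{thm:ckt} can probably also be reached by combining such theorems with \cite{ABD07}, although we have not seen it stated. Our direct proof also handles pathwidth and gives the dependence on the formal degree.

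The combination of Fourier analysis and reversible pebbling is due to Potechin \cite{Pot17} and Chan and Potechin \cite{CP14}. They used it for monotone switching networks, in particular for detecting paths and cliques. Our functional is a version of the correspondence between reversible pebbling and Nullstellensatz degree \cite{dRMNR21}, and our last step is a Cauchy--Schwarz argument in the style of Khrapchenko \cite{Khr71}. The new ingredients in the formula bound are the recursive walk and the lower bound for pebbling with cost counted by colors. They are what gives the exact treedepth of an arbitrary pattern.

\paragraph{Organization of the paper:}
Section~\ref{sec:prelim} contains the definitions and the known results that we use. Section~\ref{sec:main} proves the three main theorems, and Section~\ref{sec:cons} derives the consequences.

In the proofs we take $H$ to be connected. This is enough, because $\Sub_H$ is the conjunction of the functions of its components, each of those is a restriction of $\Sub_H$, and each of the three parameters is the maximum over the components.

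\section{Preliminaries}\label{sec:prelim}

Graphs are simple and undirected. We write $V$ and $E$ for the vertex and edge sets of $H$, and $k=|V|$. We begin with the models of computation.

\begin{definition}\label{def:circuit}
A \emph{monotone Boolean circuit} is a directed acyclic graph with one output, whose sources are labeled by variables or by $0,1$, and whose other gates are labeled $\wedge$ or $\vee$. Its \emph{size} is its number of wires. It is a \emph{formula} if every gate has out-degree at most one.

The \emph{formal degree} $\deg(g)$ of a gate is $0$ for a constant and $1$ for a variable. It is the maximum over the inputs for an $\vee$ gate, and the sum over the inputs for an $\wedge$ gate. The formal degree of the circuit is that of its output.
\end{definition}

\begin{definition}
A \emph{monotone Boolean branching program} is a directed acyclic graph with a source and a sink, whose edges are labeled by variables or constants. It accepts an input if all labels on some source--sink path evaluate to $1$. Its \emph{size} is its number of edges. Its \emph{formal degree} is the largest number of variable labels on a source--sink path.
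\end{definition}

In lower bound proofs we assume that gates have fan-in two and that constants have been eliminated. This costs a constant factor in size and does not raise the formal degree. Such a circuit is \emph{skew} if every $\wedge$ gate has a variable as one of its inputs. A branching program of size $s$ gives a skew circuit of size $O(s)$ and no larger formal degree, by computing for each node whether it is reachable from the source.

Next we define the functions to be computed.

\begin{definition}
The \emph{blow-up} of $H$ has vertex set $V\times[n]$ and an edge $\{(u,a),(v,b)\}$ for all $uv\in E$ and $a,b\in[n]$. Each of its edges $e$ has a variable $x_e$, and we identify Boolean assignments with subgraphs $G$. For $\phi\in[n]^V$, let $G_\phi$ consist of the edges $\{(u,\phi(u)),(v,\phi(v))\}$ with $uv\in E$. Then
\[
  \Sub_{H,n}=\bigvee_{\phi\in[n]^V}\ \bigwedge_{e\in G_\phi}x_e,
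  \qquad
  \ColIso_{H,n}=\sum_{\phi\in[n]^V}\ \prod_{e\in G_\phi}x_e .
\]
The function $\HOM_{H,n}$ takes a graph on $[n]$ and decides whether it admits a homomorphism from $H$.
\end{definition}

Treewidth and pathwidth have their usual meaning, and we only use them through the facts below. The treedepth of a single vertex is $1$. The treedepth of a larger connected graph $F$ is $1+\min_v\max_{F'}\td(F')$, where $F'$ ranges over the components of $F-v$.

\begin{definition}
For $S\subseteq V$, an \emph{$S$-free chain} is a sequence of edges $e_0,\dots,e_m$ of $H$, with $m\ge0$, in which consecutive edges are distinct and share an endpoint outside $S$. For $Z\subseteq E$, let $\cl_S(Z)$ be the set of edges joined to an edge of $Z$ by an $S$-free chain.
\end{definition}

\begin{fact}[Seymour and Thomas \cite{ST93}]\label{fact:haven}
If $\tw(H)\ge q$, then to each $S\subseteq V$ with $|S|\le q$ one can assign the vertex set $\beta(S)$ of a component of $H-S$, so that $\beta(T)\subseteq\beta(S)$ whenever $S\subseteq T$.
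\end{fact}

In the \emph{node search game}, all edges of $H$ are initially contaminated. A move places a searcher on a vertex or removes one. An edge is cleared when both its endpoints are occupied. When a searcher is removed, leaving the set $S$ occupied, the contaminated set $Z$ grows to $\cl_S(Z)$.

\begin{fact}[Kirousis and Papadimitriou \cite{KP86}, Kinnersley \cite{Kin92}]\label{fact:search}
The least number of searchers that can reach a state with no contaminated edge is $\pw(H)+1$.
\end{fact}

Monotone arithmetic circuits, ABPs and formulas are defined like their Boolean versions, using $+$, $\times$ and non-negative constants. Suppose that one of them computes a polynomial $f\ne0$. Delete the parts that compute zero, and replace $+$, $\times$ and positive constants by $\vee$, $\wedge$ and $1$. Since nothing cancels, we obtain the following.

\begin{fact}\label{fact:bool}
If $f\neq0$ has a monotone arithmetic circuit, ABP or formula of size $s$, then the Boolean function ``$f(G)>0$'' has a monotone circuit, branching program or formula, respectively, of size at most $s$ and formal degree at most $\deg f$.
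\end{fact}

\begin{fact}[\cite{DST02,BKS18,KPR23}]\label{fact:upper}
$\ColIso_{H,n}$ has monotone arithmetic circuits of size $O(n^{\tw(H)+1})$, ABPs of size $O(n^{\pw(H)+1})$, and formulas of size $O(n^{\td(H)})$.
\end{fact}

\section{Boolean complexity of homomorphism functions}\label{sec:main}

Facts~\ref{fact:bool} and~\ref{fact:upper} give all the upper bounds in Theorems~\ref{thm:ckt}--\ref{thm:formula}, with formal degree $|E|$. This section proves the lower bounds. As a warm-up, we note that an arithmetic lower bound need not survive the passage to Boolean computation.

\begin{proposition}
For $H=K_{t,t}$, the homomorphism polynomial needs monotone arithmetic circuits of size $\Omega(n^{t+1})$, but $\HOM_{H,n}$ has a monotone formula of size $O(n^2)$.
\end{proposition}
\begin{proof}
The first claim is \cite[Theorem 1]{KPR23}, since $\tw(K_{t,t})=t$. For the second, a graph admits a homomorphism from $K_{t,t}$ exactly when it has an edge.
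\end{proof}

The right object for the uncolored problem is the \emph{core} $H^*$, a smallest subgraph of $H$ to which $H$ has a homomorphism. Every endomorphism of $H^*$ is an automorphism.

\begin{lemma}\label{lem:core}
Let $k^*=|V(H^*)|$. By substituting variables and zeros for variables, one can obtain $\HOM_{H,n}$ from $\Sub_{H^*,n}$, and $\Sub_{H^*,n}$ from $\HOM_{H,k^*n}$.
\end{lemma}
\begin{proof}
We have $\HOM_H=\HOM_{H^*}$. For the first claim, replace $x_{\{(u,a),(v,b)\}}$ by $x_{\{a,b\}}$ if $a\ne b$, and by $0$ otherwise. For the second, identify $[k^*n]$ with $V(H^*)\times[n]$ and set the variables outside the blow-up to $0$. A homomorphism $\psi$ from $H^*$ to a subgraph of the blow-up projects to an endomorphism $\alpha$ of $H^*$. Then $\psi\circ\alpha^{-1}$ is a homomorphism that preserves colors.
\end{proof}

From here on we work with $\Sub_H$.

\paragraph{Parity instances.}
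Fix a vertex $v_0\in V$. A \emph{label} of $v\in V$ is a map $\tau_v$ from the edges at $v$ to $\mathbb F_2$ whose values sum to $1$ if $v=v_0$, and to $0$ otherwise. A \emph{labeling} $\tau$ chooses a label for each vertex. It \emph{breaks} the edge $uv$ if $\tau_u(uv)\ne\tau_v(uv)$. Summing all values shows that every labeling breaks an odd number of edges. For $S\subseteq V$ and $Z\subseteq E$, define
\[
  W(S,Z)=\{\tau|_S : \tau\text{ is a labeling that breaks no edge outside }Z\}.
\]

\begin{lemma}\label{lem:W}
We have $W(S,\cl_S(Z))=W(S,Z)$. If $Z\ne\emptyset$, then $W(S,Z)\ne\emptyset$.
\end{lemma}
\begin{proof}
Changing $\tau_v$ on two edges at $v$ gives another label of $v$, and toggles whether each of those two edges is broken. Doing so along an $S$-free chain $e_0,\dots,e_m$ with $e_0\neq e_m$ toggles only $e_0$ and $e_m$, and leaves $\tau|_S$ unchanged. Hence, if all broken edges lie in $\cl_S(Z)$, we can repair those outside $Z$ one at a time without changing $\tau|_S$. This proves one inclusion, and the other holds because $Z\subseteq\cl_S(Z)$.

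If $Z\ne\emptyset$, then $\cl_\emptyset(Z)=E$ because $H$ is connected. So the same repair turns any labeling into one that breaks only edges of $Z$.
\end{proof}

For each host vertex $(v,a)$, independently choose a uniformly random label $y_{v,a}$ of $v$. Let $G^y$ contain the edge $\{(u,a),(v,b)\}$ of the blow-up exactly when $y_{u,a}(uv)=y_{v,b}(uv)$. Every labeling breaks an edge, so $\Sub_{H,n}(G^y)=0$ for all $y$. Put $\gamma=4^{-|E|}$. There are at most $1/\gamma$ labelings. Therefore any host vertices of distinct colors receive any prescribed labels with probability at least $\gamma$.

\begin{definition}
Let $q\ge2$. A \emph{position} is a pair $(S,Z)$ with $S\subseteq V$ and $Z\subseteq E$. It is \emph{$q$-derivable} if it can be obtained by the following rules.
\begin{enumerate}
\item[(D1)] For $uv\in E$, derive $(\{u,v\},E\setminus\{uv\})$.
\item[(D2)] From $(S_1,Z_1)$ and $(S_2,Z_2)$ with $|S_1\cup S_2|\le q$, derive $(S_1\cup S_2,Z_1\cap Z_2)$.
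\item[(D3)] From $(S,Z)$ and $S'\subsetneq S$, derive $(S',\cl_{S'}(Z))$.
\end{enumerate}
It is \emph{linearly} $q$-derivable if, in each use of (D2), one of the premises is of the form (D1).
\end{definition}

The next lemma is the common part of the circuit and branching program bounds.

\begin{lemma}\label{lem:approx}
Let $2\le q<k$, and consider a monotone circuit for $\Sub_{H,n}$ with $s$ gates and formal degree at most $D$.
\begin{enumerate}
\item[(a)] If every $q$-derivable position has $Z\ne\emptyset$, then $s=\Omega(n^{q+1}/\lambda^{q+1})$.
\item[(b)] If the circuit is skew and every linearly $q$-derivable position has $Z\ne\emptyset$, then $s=\Omega(n^{q+1}/\lambda^{q-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r=\lceil c_0\lambda\rceil$, where $c_0$ is a large constant depending on $H$. We may assume that $s\le n^{q+1}$, and that $n$ is large enough for $2\le r\le n$.

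A \emph{term} is a pair $\theta=(\rho,Z)$, where $\rho\in[n]^S$ for some $S\subseteq V$ and $Z\subseteq E$. Its position is $(S,Z)$. We say that $\phi\in[n]^V$ \emph{matches} $\theta$ if $\phi|_S=\rho$. We say that $y$ \emph{passes} $\theta$ if $(y_{v,\rho(v)})_{v\in S}\in W(S,Z)$.

A \emph{sunflower} consists of $r$ terms $(\rho_1,Z),\dots,(\rho_r,Z)$, called petals, with the same position $(S,Z)$ and the following property. For some $S'\subsetneq S$, the maps $\rho_i$ agree on $S'$ and take $r$ distinct values at each vertex of $S\setminus S'$. Its \emph{kernel} is the term $(\rho_1|_{S'},\cl_{S'}(Z))$. To \emph{pluck} the sunflower is to replace its petals by its kernel. To \emph{reduce} a set of terms is to pluck sunflowers in it until none remains. Each plucking makes the set smaller, so a reduction involves at most $2^{|E|}(n+1)^k$ pluckings.

\medskip\noindent\emph{Approximators.}
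We assign a set of terms $\A_g$ to each gate $g$, in topological order.
\begin{enumerate}
\item The variable $x_{\{(u,a),(v,b)\}}$ receives the single term $((u\mapsto a,\,v\mapsto b),\,E\setminus\{uv\})$.
\item The gate $g_1\vee g_2$ receives a reduction of $\A_{g_1}\cup\A_{g_2}$.
\item For the gate $g_1\wedge g_2$, call $(\rho_1,Z_1)\in\A_{g_1}$ and $(\rho_2,Z_2)\in\A_{g_2}$, with domains $S_1$ and $S_2$, \emph{compatible} if $\rho_1$ and $\rho_2$ agree on $S_1\cap S_2$. For each compatible pair with $|S_1\cup S_2|\le q$, form the term $(\rho_1\cup\rho_2,Z_1\cap Z_2)$. The gate receives a reduction of the set of these terms. Compatible pairs with $|S_1\cup S_2|>q$ are \emph{discarded}.
\end{enumerate}
All positions that occur are $q$-derivable. If the circuit is skew, they are linearly $q$-derivable. So in both (a) and (b), every term that occurs has $Z\ne\emptyset$.

\medskip\noindent\emph{Counting terms.}
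Fix a position $(S,Z)$, a subset $S_0\subseteq S$, and a map $\rho_0\in[n]^{S_0}$. Put $j=|S\setminus S_0|$. We claim that $\A_g$ has at most $j!\,r^j$ terms with this position that extend $\rho_0$.

The case $j=0$ is clear. For $j>0$, take a maximal collection of such terms that pairwise differ at every vertex of $S\setminus S_0$. It has fewer than $r$ members, because $\A_g$ contains no sunflower. By maximality, each of the terms being counted agrees with some member at some vertex of $S\setminus S_0$. There are at most $jr$ choices of a member and a vertex. By induction, each choice accounts for at most $(j-1)!\,r^{j-1}$ terms. This proves the claim.

\medskip\noindent\emph{Yes-instances.}
Call $\phi$ \emph{lost} at an $\wedge$ gate if it matches both terms of a pair discarded there. A map that matches a petal also matches the kernel. So, by induction over the gates, if $\phi$ is lost nowhere and $g(G_\phi)=1$, then $\phi$ matches a term of $\A_g$.

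Fix an $\wedge$ gate and two positions $(S_1,Z_1)$ and $(S_2,Z_2)$ with $j=|S_1\cup S_2|\ge q+1$. By the claim, the number of compatible pairs with these positions is $O(r^{|S_1|}\cdot r^{|S_2\setminus S_1|})=O(r^j)$. A uniformly random $\phi$ matches a given pair with probability $n^{-j}$. There are $O(1)$ positions and $r\le n$, so
\begin{equation}\label{eq:lost}
  \Pr_\phi[\phi\text{ is lost at the gate}]=O(r^{q+1}/n^{q+1}).
\end{equation}
In a skew circuit, one input has a single term, whose domain has size two. The number of pairs is then $O(r^{j-2})$, and the bound in \eqref{eq:lost} improves to $O(r^{q-1}/n^{q+1})$.

\medskip\noindent\emph{No-instances.}
For a term $\theta$ and a gate $g$, let
\[
  \delta(\theta,g)=\Pr_y[\,y\text{ passes }\theta\text{ and }g(G^y)=0\,].
\]
We show that $\delta(\theta,g)<\gamma$ for every $\theta\in\A_g$ when $g$ is the output. Two properties are immediate from the definition of $W$. If $y$ passes the term of a variable, then that variable is $1$ on $G^y$. If $y$ passes $(\rho_1\cup\rho_2,Z_1\cap Z_2)$, then it passes both $(\rho_1,Z_1)$ and $(\rho_2,Z_2)$.

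Now consider a sunflower as above, and let $\nu$ be the number of petals that $y$ passes. Condition on the labels $y_{v,\rho_1(v)}$ for $v\in S'$, and suppose that $y$ passes the kernel. By Lemma~\ref{lem:W}, these labels extend to a labeling $\tau$ that breaks only edges of $Z$. Petal $i$ is passed whenever $y_{v,\rho_i(v)}=\tau_v$ for all $v\in S\setminus S'$. These $r$ events concern disjoint sets of host vertices on which we have not conditioned. So they are independent, and each has probability at least $\gamma$. The Chernoff bound gives
\begin{equation}\label{eq:pluck}
  \Pr_y[\,y\text{ passes the kernel and }\nu<\gamma r/2\,]\le\varepsilon,
  \qquad\text{where }\varepsilon=e^{-\gamma r/8}.
\end{equation}

Suppose first that $\lambda=\log_2 n$. By \eqref{eq:pluck}, except with probability $s\,2^{|E|}(n+1)^k\varepsilon$, at every plucking $y$ passes some petal if it passes the kernel. For such $y$, induction shows that $g(G^y)=1$ whenever $y$ passes a term of $\A_g$. The exceptional probability is less than $\gamma$ if $c_0$ is large enough.

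Suppose next that $\lambda=D$, and put $\kappa=2/\gamma$. For a term $\theta$ with domain $S$ that occurs during the construction of $\A_g$, let $m=2\deg(g)-|S|$. We prove, by induction along the construction, that
\begin{equation}\label{eq:degree}
  m\ge0\qquad\text{and}\qquad\delta(\theta,g)\le(\kappa^m-1)\varepsilon .
\end{equation}
At a variable, $m=0$ and $\delta=0$. When a term is inherited by an $\vee$ gate, $m$ does not decrease and $\delta$ does not increase. When terms with values $m_1,m_2$ are merged at an $\wedge$ gate, we have $m\ge m_1+m_2$ and
\[
  \delta\le(\kappa^{m_1}-1)\varepsilon+(\kappa^{m_2}-1)\varepsilon\le(\kappa^{m_1+m_2}-1)\varepsilon .
\]
Finally, let $\theta$ be the kernel of petals $\theta_1,\dots,\theta_r$ with common value $m'$, so that $m\ge m'+1$. Apply \eqref{eq:pluck}, and Markov's inequality to $\nu\cdot\mathbf 1[g(G^y)=0]$. Since $\kappa\ge2$, we get
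\[
  \delta(\theta,g)\le\varepsilon+\frac{2}{\gamma r}\sum_{i=1}^r\delta(\theta_i,g)
  \le\varepsilon+\kappa(\kappa^{m'}-1)\varepsilon\le(\kappa^{m'+1}-1)\varepsilon .
\]
This proves \eqref{eq:degree}. At the output it gives $\delta\le\kappa^{2D}e^{-\gamma c_0D/8}$, which is less than $\gamma$ if $c_0$ is large enough.

\medskip\noindent\emph{Conclusion.}
Let $g$ be the output, and suppose that $\theta\in\A_g$. As $Z\ne\emptyset$, Lemma~\ref{lem:W} shows that $y$ passes $\theta$ with probability at least $\gamma$. Since $g(G^y)=0$ for all $y$, we get $\delta(\theta,g)\ge\gamma$, a contradiction. So $\A_g$ is empty. But $g(G_\phi)=1$ for all $\phi$, so every $\phi$ is lost at some gate. A union bound with \eqref{eq:lost}, or with its skew version, gives (a) and (b).
\end{proof}

\begin{theorem}[Theorem~\ref{thm:ckt} restated]
Monotone circuits of formal degree at most $D$ for $\Sub_{H,n}$ have size $\Omega\bigl(n^{\tw(H)+1}/\lambda^{\tw(H)+1}\bigr)$.
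\end{theorem}
\begin{proof}
Let $q=\tw(H)$. The function depends on all of its $|E|n^2$ variables, which settles the case $q=1$. For $q\ge2$, take $\beta$ from Fact~\ref{fact:haven}. We claim that in each $q$-derivable position $(S,Z)$, the set $Z$ contains every edge with an endpoint in $\beta(S)$.

For (D1), both endpoints of the only missing edge lie in $S$. For (D2), we have $\beta(S_1\cup S_2)\subseteq\beta(S_1)\cap\beta(S_2)$. For (D3), the set $Z$ contains an edge $e$ with an endpoint in $\beta(S)\subseteq\beta(S')$. The set $\beta(S')$ is connected and avoids $S'$. So every edge with an endpoint in $\beta(S')$ is joined to $e$ by an $S'$-free chain.

The claim shows that $Z\ne\emptyset$, and Lemma~\ref{lem:approx}(a) applies.
\end{proof}

\begin{theorem}[Theorem~\ref{thm:bp} restated]
Monotone branching programs of formal degree at most $D$ for $\Sub_{H,n}$ have size $\Omega\bigl(n^{\pw(H)+1}/\lambda^{\pw(H)-1}\bigr)$.
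\end{theorem}
\begin{proof}
Let $q=\pw(H)$. The case $q=1$ again follows by counting variables. Let $q\ge2$. We claim that if $(S,Z)$ is linearly $q$-derivable, then $q$ searchers in the node search game can reach a state where exactly $S$ is occupied and all contaminated edges lie in $Z$.

For (D1), place searchers on $u$ and $v$. For (D2) with premises $(S_1,Z_1)$ and $(\{u,v\},E\setminus\{uv\})$, first reach a state for $(S_1,Z_1)$, and then occupy $u$ and $v$ as well. This uses $|S_1\cup\{u,v\}|\le q$ searchers, clears $uv$, and contaminates nothing. For (D3), remove the searchers on $S\setminus S'$. The contamination stays inside $\cl_{S'}(Z)$.

By Fact~\ref{fact:search}, $q$ searchers cannot clear all edges, so $Z\ne\emptyset$. Now convert the branching program to a skew circuit and apply Lemma~\ref{lem:approx}(b).
\end{proof}

\paragraph{A walk that witnesses treedepth.}
We turn to formulas. Let $d=\td(H)\ge2$. Call a nonempty set $C\subseteq V$ connected if $H[C]$ is connected. By induction on $|C|$, fix for each connected $C$ a walk $\omega(C)$ in $H[C]$ that contains $\omega(C')$ as a contiguous subwalk for every connected $C'\subsetneq C$. Such a walk exists because $H[C]$ is connected. For $|C|=1$ it consists of one vertex.

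Extend $\omega(V)$ by one step at each end, to a walk $w_1,\dots,w_N$ in $H$. Its length $N$ depends only on $H$. Let $I=\{2,\dots,N-1\}$. We call $w_i$ the \emph{color} of the index $i$, and write $\col(P)=\{w_i:i\in P\}$.

\begin{definition}
Let $S\subseteq V$ with $|S|\le d-1$. An interval $J\subseteq I$ is \emph{$S$-hard} if $(w_i)_{i\in J}=\omega(C)$ for some connected $C$ with $C\cap S=\emptyset$ and $\td(H[C])\ge d-|S|$.
\end{definition}

An $S$-hard interval is nonempty and has no color in $S$. The interval $I$ is $\emptyset$-hard.

\begin{lemma}\label{lem:nest}
If $S\subseteq T$ and $|T|\le d-1$, then every $S$-hard interval contains a $T$-hard interval.
\end{lemma}
\begin{proof}
It suffices to treat $T=S\cup\{c\}$ with $c\notin S$. Let $C$ witness that $J$ is $S$-hard. If $c\notin C$, then $J$ itself is $T$-hard. Otherwise, since $\td(H[C])\ge d-|S|\ge2$, some component $C'$ of $H[C]-c$ has treedepth at least $d-|T|$. The walk $\omega(C)$ contains $\omega(C')$.
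\end{proof}

Think of a set $P\subseteq\{2,\dots,N\}$ as a placement of pebbles. In reversible pebbling, a pebble may be put on or taken off $i+1$ when $i=1$ or $i$ carries a pebble. We now define an invariant of such moves, valid as long as fewer than $d$ colors are in use. For an interval $J$, let $\nxt_P(J)$ be the least element of $P$ greater than $\max J$, if there is one.

\begin{definition}
A \emph{stack} is a sequence $c_1,\dots,c_m$ of distinct vertices of $H$ with $0\le m\le d-1$. Write $S_j=\{c_1,\dots,c_j\}$. The stack \emph{guards} $P$ if $\col(P)\subseteq S_m$ and, for each $1\le j\le m$,
\begin{equation}\label{eq:guard}
  \text{for every $S_j$-hard $J$, either $\nxt_P(J)$ does not exist or its color is in $S_{j-1}$.}
\end{equation}
The set $P$ is \emph{safe} if some stack guards it.
\end{definition}

\begin{lemma}\label{lem:safe}
\begin{enumerate}
\item[(a)] The empty set is safe, and no safe set contains $N$.
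\item[(b)] Let $P\subseteq\{2,\dots,N\}$ and $1\le i<N$, with $i=1$ or $i\in P$. Put $P^+=P\cup\{i+1\}$. If $|\col(P^+)|\le d-1$, then $P$ is safe if and only if $P^+$ is safe.
\end{enumerate}
\end{lemma}
\begin{proof}
The empty stack guards $\emptyset$. Suppose that a stack guards a set $P$ containing $N$. Then $m\ge1$, and by Lemma~\ref{lem:nest} there is an $S_1$-hard interval $J\subseteq I$. The index $\nxt_P(J)$ exists, so its color lies in $S_0=\emptyset$, which is impossible. This proves (a). For (b) we need two claims.

\medskip\noindent\emph{Claim 1. If $Q$ is safe, $\col(Q)\subseteq T$ and $|T|\le d-1$, then $Q$ is guarded by a stack whose set of entries is exactly $T$.}

Start with any stack that guards $Q$. We first show that an entry $c_a\notin\col(Q)$ can be deleted. Let $S'_j$ denote the initial sets of the shortened stack. Condition \eqref{eq:guard} is unchanged for $j<a$. For $a\le j\le m-1$, we have
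\[
  S'_j=S_{j+1}\setminus\{c_a\},\qquad S'_{j-1}=S_j\setminus\{c_a\}.
\]
Let $J$ be $S'_j$-hard, and suppose that $\nxt_Q(J)$ exists. By Lemma~\ref{lem:nest}, $J$ contains an $S_{j+1}$-hard interval $J'$, and then $p=\nxt_Q(J')$ exists. The color of $p$ lies in $S_j$ by \eqref{eq:guard}, and it is not $c_a$. So it lies in $S'_{j-1}$. No index of $J$ has such a color, so $p\notin J$. Hence $p=\nxt_Q(J)$, and \eqref{eq:guard} holds for the shortened stack.

Delete all entries outside $\col(Q)$ in this way. Then append the missing elements of $T$ one at a time. When $c_{m+1}$ is appended, the new condition \eqref{eq:guard} for $j=m+1$ holds because $\col(Q)\subseteq S_m$.

\medskip\noindent\emph{Claim 2. If a stack guards $Q$ and $1\le j\le m$, then $\max J\notin Q$ for every $S_j$-hard $J$.}

We use downward induction on $j$. For $j=m$, the interval $J$ has no color in $S_m\supseteq\col(Q)$. Let $j<m$, and suppose that $\max J\in Q$. Take an $S_{j+1}$-hard interval $J'\subseteq J$. By induction $\max J'\notin Q$, so $\max J'<\max J$. Then $\nxt_Q(J')$ exists and lies in $J$. By \eqref{eq:guard} its color is in $S_j$. This contradicts the fact that $J$ is $S_j$-hard.

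\medskip
Now suppose that one of $P$ and $P^+$ is safe. By Claim 1, it is guarded by a stack whose set of entries is $\col(P^+)$. Let $J$ be $S_j$-hard, with $1\le j\le m$. If $i=1$, then $\max J\ge i+1$ because $J\subseteq I$. Otherwise $i$ belongs to both $P$ and $P^+$, and Claim 2 gives $\max J\ne i$. So either $\max J\ge i+1$, or $\max J<i$ and $i\in P$. In both cases, the presence of $i+1$ has no effect on the first pebble after $J$. Thus the same stack guards both sets.
\end{proof}

\paragraph{From pebbles to a linear functional.}
For $\sigma\in\{0,1\}^I$, set $\sigma_1=1$ and $\sigma_N=0$. Say that $\sigma$ \emph{violates} $e\in E$ if there is an $i<N$ with $\{w_i,w_{i+1}\}=e$, $\sigma_i=1$ and $\sigma_{i+1}=0$. Every $\sigma$ violates some edge. Whether it violates $e$ depends only on the coordinates in $I_e=\{i\in I:w_i\in e\}$.

The monomials $\sigma_P=\prod_{i\in P}\sigma_i$, for $P\subseteq I$, form a basis of the real functions on $\{0,1\}^I$. Define a linear functional $L$ by
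\[
  L(\sigma_P)=\mathbf 1[P\text{ is safe}].
\]
By Lemma~\ref{lem:safe}(a), $L(1)=1$.

\begin{lemma}\label{lem:L}
Let $e\in E$ and $e\subseteq T\subseteq V$, with $|T|\le d-1$. Suppose that $f\colon\{0,1\}^I\to\mathbb R$ depends only on coordinates with colors in $T$, and that $f(\sigma)=0$ unless $\sigma$ violates $e$. Then $L(f)=0$.
\end{lemma}
\begin{proof}
Split $f$ according to the first index $i$ at which $e$ is violated. This writes $f=\sum_i\sigma_i(1-\sigma_{i+1})f_i$, where the sum is over $i$ with $\{w_i,w_{i+1}\}=e$, and each $f_i$ depends only on coordinates with colors in $T$. So it suffices to consider a function $\sigma_Q\,\sigma_i(1-\sigma_{i+1})$ with $\col(Q)\subseteq T$.

Put $P=(Q\cup\{i\})\setminus\{1\}$ and $P^+=P\cup\{i+1\}$. The function equals $\sigma_P-\sigma_{P^+}$ if $i+1<N$. It equals $\sigma_P$ if $i+1=N$, and then $P^+$ is not safe by Lemma~\ref{lem:safe}(a). In both cases, $L$ maps it to $\mathbf 1[P\text{ is safe}]-\mathbf 1[P^+\text{ is safe}]$. Since $\col(P^+)\subseteq T$, this is $0$ by Lemma~\ref{lem:safe}(b).
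\end{proof}

\begin{theorem}[Theorem~\ref{thm:formula} restated]
The monotone formula complexity of $\Sub_{H,n}$ is $\Theta\bigl(n^{\td(H)}\bigr)$.
\end{theorem}
\begin{proof}
The upper bound follows from Facts~\ref{fact:bool} and~\ref{fact:upper}. We show that a formula for $\Sub_{H,n}$ with $s$ leaves has $s\ge16^{-N}n^d$.

\medskip\noindent\emph{No-instances.}
For $z\in\{0,1\}^{I\times[n]}$ and $\phi\in[n]^V$, define $\sigma(\phi,z)\in\{0,1\}^I$ by $\sigma(\phi,z)_i=z_{i,\phi(w_i)}$. Whether $\sigma(\phi,z)$ violates $uv$ depends on $\phi$ only through $\phi(u)$ and $\phi(v)$. So we may define $G^z$ by deleting from the blow-up every edge $\{(u,\phi(u)),(v,\phi(v))\}$ such that $\sigma(\phi,z)$ violates $uv$. Every $\sigma$ violates some edge, so $\Sub_{H,n}(G^z)=0$ for all $z$.

\medskip\noindent\emph{Rectangles.}
We use the standard partition into rectangles \cite{KW90}. Each gate $g$ receives a set $X_g\times Y_g$ such that $g(G_\phi)=1$ for $\phi\in X_g$ and $g(G^z)=0$ for $z\in Y_g$. The output receives all pairs $(\phi,z)$. An $\vee$ gate divides $X_g$ between its inputs, according to the first input that evaluates to $1$. An $\wedge$ gate divides $Y_g$, according to the first input that evaluates to $0$.

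The rectangles $X_\ell\times Y_\ell$ of the leaves partition the set of all pairs. If $\xi_\ell$ and $\eta_\ell$ denote the densities of $X_\ell$ and $Y_\ell$, then
\begin{equation}\label{eq:partition}
  \sum_\ell\xi_\ell\,\eta_\ell=1 .
\end{equation}
Let leaf $\ell$ carry the variable $x_{\{(u,a),(v,b)\}}$, and put $e_\ell=uv$. Every $\phi\in X_\ell$ has $\phi(u)=a$ and $\phi(v)=b$. If also $z\in Y_\ell$, then $\sigma(\phi,z)$ violates $e_\ell$.

\medskip\noindent\emph{Fourier expansion.}
Let $z$ be uniformly random. For $A\subseteq I\times[n]$, put
\[
  \widehat Y_\ell(A)=\Ex_z\Bigl[\mathbf 1[z\in Y_\ell]\prod_{(i,a)\in A}(1-2z_{i,a})\Bigr].
\]
Parseval's identity gives $\sum_A\widehat Y_\ell(A)^2=\eta_\ell$. For $P\subseteq I$, write
\[
  P[\phi]=\{(i,\phi(w_i)):i\in P\},\qquad\chi_P(\sigma)=\prod_{i\in P}(1-2\sigma_i).
\]
Fix $\phi$. For each leaf $\ell$ with $\phi\in X_\ell$, define
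\begin{equation}\label{eq:expand}
  f_\ell(\sigma)=\Pr_z[\,z\in Y_\ell\mid\sigma(\phi,z)=\sigma\,]=\sum_{P\subseteq I}\widehat Y_\ell(P[\phi])\,\chi_P(\sigma).
\end{equation}
The sets $Y_\ell$ of these leaves partition $\{0,1\}^{I\times[n]}$, so their functions $f_\ell$ sum to $1$. Moreover, $f_\ell(\sigma)=0$ unless $\sigma$ violates $e_\ell$.

Call $P$ \emph{large for $\ell$} if $|\col(P)\cup e_\ell|\ge d$. We claim that the sets that are not large contribute $0$ to $L(f_\ell)$ in total. Write $e=e_\ell$, and group the summands of \eqref{eq:expand} according to $Q=P\setminus I_e$. All sets $P$ in a group have $\col(P)\cup e=\col(Q)\cup e$. The sum of the group is $\chi_Qh_Q$, where $h_Q$ is the average of $f_\ell\chi_Q$ over the coordinates outside $I_e$. Violation of $e$ depends only on the coordinates in $I_e$, so $h_Q$ also vanishes unless $e$ is violated. If $|\col(Q)\cup e|\le d-1$, then Lemma~\ref{lem:L} gives $L(\chi_Qh_Q)=0$. This proves the claim.

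Expanding $\chi_P$ into monomials shows that $|L(\chi_P)|\le3^{|P|}$. Therefore, for every $\phi$,
\begin{equation}\label{eq:key}
  1=L(1)=\sum_{\ell:\,\phi\in X_\ell}L(f_\ell)
  \le\sum_\ell\ \sum_{P\text{ large for }\ell}3^{|P|}\;\mathbf 1[\phi\in X_\ell]\;\bigl|\widehat Y_\ell(P[\phi])\bigr| .
\end{equation}

\medskip\noindent\emph{Averaging.}
Let $\phi$ be uniformly random, and let $P$ be large for $\ell$. For any fixed $A$, the two conditions $\phi\in X_\ell$ and $P[\phi]=A$ determine $\phi$ on $\col(P)\cup e_\ell$. So they hold together with probability at most $n^{-d}$. Hence
\[
  \Ex_\phi\bigl[\mathbf 1[\phi\in X_\ell]\,\widehat Y_\ell(P[\phi])^2\bigr]\le n^{-d}\sum_A\widehat Y_\ell(A)^2=n^{-d}\eta_\ell ,
\]
and the Cauchy--Schwarz inequality gives
\[
  \Ex_\phi\bigl[\mathbf 1[\phi\in X_\ell]\,|\widehat Y_\ell(P[\phi])|\bigr]\le n^{-d/2}\sqrt{\xi_\ell\,\eta_\ell}.
\]
Now average \eqref{eq:key} over $\phi$, and use $\sum_{P\subseteq I}3^{|P|}\le4^N$. A second application of Cauchy--Schwarz, together with \eqref{eq:partition}, yields
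\[
  1\le4^Nn^{-d/2}\sum_\ell\sqrt{\xi_\ell\,\eta_\ell}\le4^Nn^{-d/2}\sqrt s .
\]
So $s\ge16^{-N}n^d$.
\end{proof}

\section{Consequences}\label{sec:cons}

We first return to the uncolored problem.

\begin{theorem}\label{thm:hom}
Let $H^*$ be the core of $H$. The monotone Boolean formula complexity of $\HOM_{H,n}$ is $\Theta(n^{\td(H^*)})$. Up to polylogarithmic factors, its monotone circuit complexity is $n^{\tw(H^*)+1}$ and its monotone branching program complexity is $n^{\pw(H^*)+1}$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:core}, in each of the three models the complexity of $\HOM_{H,n}$ lies between those of $\Sub_{H^*,\lfloor n/k^*\rfloor}$ and $\Sub_{H^*,n}$. Apply Theorems~\ref{thm:ckt}--\ref{thm:formula} to $H^*$.
\end{proof}

Next we return to arithmetic computation. A polynomial $f$ with non-negative coefficients, in the variables of the blow-up, \emph{detects} $H$ if for every subgraph $G$ we have $f(G)>0$ exactly when $\Sub_{H,n}(G)=1$. Examples are all positive powers of $\ColIso_{H,n}$, and its product with any polynomial that has non-negative coefficients and a nonzero constant term.

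\begin{theorem}\label{thm:poly}
Let $f$ detect $H$, and let $\lambda=\min\{\deg f,\log_2n\}$. Then monotone arithmetic circuits, ABPs and formulas for $f$ have size
\[
  \Omega\bigl(n^{\tw(H)+1}/\lambda^{\tw(H)+1}\bigr),\qquad
  \Omega\bigl(n^{\pw(H)+1}/\lambda^{\pw(H)-1}\bigr),\qquad
  \Omega\bigl(n^{\td(H)}\bigr),
\]
respectively.
\end{theorem}
\begin{proof}
By Fact~\ref{fact:bool}, a computation of $f$ gives a monotone Boolean computation of $\Sub_{H,n}$ of the same kind, with no larger size and with formal degree at most $\deg f$. Apply Theorems~\ref{thm:ckt}--\ref{thm:formula}.
\end{proof}

For $f=\ColIso_{H,n}$ we have $\lambda\le|E|$, so all three bounds match Fact~\ref{fact:upper} up to constant factors. By \cite[Lemma 1]{KPR23}, the homomorphism polynomial has the same monotone complexity as $\ColIso_H$ up to constant factors. Theorem~\ref{thm:poly} therefore contains the lower bounds in Theorems 1--3 of \cite{KPR23}.

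\end{document}
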